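# The DK conjecture for all simple flips and flops of Grassmannian type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the DK conjecture of Bondal–Orlov and Kawamata for every simple flip whose exceptional divisor is a family of flag varieties $\mathrm{Fl}(k,k+1;N)$, for all $k$ and $N$. In particular, Kanemitsu's simple flops of type $A^G_{2k}$ induce derived equivalences for all $k$. We deduce that the associated Calabi–Yau pairs, of dimension $k^2-1$, are derived equivalent. We also construct a noncommutative crepant resolution of the flopping singularity.

## 1. Introduction

We work over $\mathbb C$. Varieties are quasi-projective, functors are derived, and "generate" means generate as a thick subcategory.

The DK conjecture [BO, Ka] predicts that a flop of smooth varieties induces an equivalence of derived categories, and that a flip induces a fully faithful functor. The basic test cases are the *simple* flips and flops, which are resolved by one smooth blow-up on each side [Kan, LX2].

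Fix integers $1\le k\le l$, put $N=k+l+1$ and $V=\mathbb C^N$, and consider
$$M_-=\mathrm{Gr}(k,V)\xleftarrow{\ p_-\ }W=\mathrm{Fl}(k,k+1;V)\xrightarrow{\ p_+\ }M_+=\mathrm{Gr}(k+1,V).\tag{1.1}$$
Here $p_-$ is a $\mathbb P^l$-bundle and $p_+$ is a $\mathbb P^k$-bundle. By duality, assuming $k\le l$ loses nothing.

**Definition.** A *Grassmannian flip of type $(k,l)$* is a diagram of smooth varieties $X_-\xleftarrow{\pi_-}X\xrightarrow{\pi_+}X_+$ such that:

- $\pi_\pm$ are the blow-ups of smooth centres $Z_\pm$, with the same exceptional divisor $E$;
- $Z_-\leftarrow E\to Z_+$ is an étale locally trivial family of diagrams (1.1) over a smooth variety $B$.

Then $\pi_+^*K_{X_+}=\pi_-^*K_{X_-}+(l-k)E$. For $k=l$ these are the simple flops of type $A^G_{2k}$ in [Kan].

### Previous results

To my knowledge, the conjecture was known for the following types.

- Type $(1,1)$ is a Mukai flop (Kawamata [Ka], Namikawa [Na]).
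- Type $(1,l)$ is due to Leung–Xie [LX1] for $B$ a point, and to Rampazzo [R3] for flag bundles. See also [FKMR].
- Type $(2,2)$ is due to Morimura [Mo], following Kapustka–Rampazzo [KR]. Families are treated in [R1], and tilting bundles in [DHKR].

Beyond standard and Mukai flops, derived equivalence was known for only finitely many types of simple flop: $A_4^G$, $C_2$ [Se], $G_2$ [U], $G_2^\dagger$ and $D_4$ [X, Ha], and $D_5$ [RX]. Counterexamples to the conjecture for arbitrary K-inequalities have recently been announced [C].

### New results

**Theorem A.** For every Grassmannian flip of type $(k,l)$ there is a thick subcategory $\mathcal D\subset D^b(X)$ such that $\pi_{-*}:\mathcal D\to D^b(X_-)$ is an equivalence and $\pi_{+*}:\mathcal D\to D^b(X_+)$ is fully faithful. The resulting fully faithful functor
$$\Phi:D^b(X_-)\longrightarrow D^b(X_+)$$
is an equivalence when $k=l$.

**Theorem B.** Let $Z_-\leftarrow E\to Z_+$ be a family over $B$ as above, let $L$ be a line bundle on $E$ restricting to $\mathcal O(1,1)$ on the fibres, and let $\sigma\in H^0(E,L)$. Suppose that the zero loci $Y_\pm\subset Z_\pm$ of the sections $p_{\pm*}\sigma$ are smooth of the expected codimension. Then there is a fully faithful functor $D^b(Y_-)\to D^b(Y_+)$, which is an equivalence when $k=l$.

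Take $B$ to be a point, $\sigma$ general and $k\ge2$. If $k<l$, then $Y_-$ has ample canonical bundle and $Y_+$ is Fano. If $k=l$, then $Y_\pm$ are Calabi–Yau manifolds of dimension $k^2-1$ and Picard rank one, which are not birational by [R2]. Their derived equivalence was known for $k=2$ [KR].

**Theorem C.** Let $k=l$. The ring $R=\bigoplus_{i\ge0}H^0(W,\mathcal O(i,i))$ has a noncommutative crepant resolution that is derived equivalent to both of the small resolutions $\operatorname{Tot}\big((p_{\pm*}\mathcal O(1,1))^\vee\big)$ of $\operatorname{Spec}R$.

Simple flips of the other Dynkin types are not treated here.

### Method

We take $\mathcal D$ to consist of the objects whose restriction to each fibre of $E\to B$ lies in a fixed subcategory $\mathcal A\subset D^b(W)$. Section 2 gives a criterion for $\pi_{\pm*}$ to be fully faithful on such a category. Section 3 constructs full exceptional collections on Grassmannians by minimizing a quadratic form. One particular form yields an $\mathcal A$ that meets the criterion on both sides (Section 4).

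The form of $\mathcal D$ follows Kuznetsov's categorical resolutions [Ku]. Section 2 adapts the window technique of [HL, BFK]. The use of weight polytopes is inspired by Špenko–Van den Bergh [SV], and reading Young diagrams modulo $N$ by Fonarev [F].

## 2. A criterion for a blow-up

Let $\pi:X\to X'$ be either of $\pi_\pm$, and drop the sign. The centre $Z$ has codimension $r$, ideal $\mathcal I$ and normal bundle $\mathcal N$. Write $p:E\to Z$ for the projection and put $L=\mathcal O_E(-E)$. On each fibre $E_t\cong W$, the bundle $L$ has degree one on the lines contracted by $p_-$ and by $p_+$, so it is $\mathcal O(1,1)$. All projections to $B$ are denoted by $f$.

Let $\mathfrak N=[\operatorname{Tot}\mathcal N/\mathbb G_m]$, with projection $\bar p:\mathfrak N\to Z$. It contains $E$ as an open substack, with $\mathcal O(1)|_E=L$. We have
$$\bar p_*\mathcal O(i)=0\quad(i<0),\qquad \bar p_*\mathcal O(i)\xrightarrow{\ \sim\ }p_*L^i\quad(i\ge1-r).\tag{2.1}$$

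Say that an object of $D^b(\mathfrak N)$ has *twists in $J\subset\mathbb Z$* if it lies in the subcategory generated by the $\bar p^*C(i)$ with $C\in D^b(Z)$ and $i\in J$. By (2.1) and the projective bundle formula, restriction to $E$ is an equivalence from the objects with twists in $[1-r,0]$ to $D^b(E)$. Denote its inverse by $F\mapsto\widetilde F$. It commutes with base change on $B$. Write $\mathfrak N^0$ for the corresponding stack for the single fibre $W\to M$.

The family is associated with a $\mathrm{PGL}(V)$-torsor over $B$. Let $\mathcal A\subset D^b(W)$ be generated by a $\mathrm{PGL}(V)$-equivariant bundle $A$. Then $A$ induces a bundle $A_B$ on $E$, and the following category is well defined:
$$\mathcal D=\{F\in D^b(X):\ F|_{E_t}\in\mathcal A\text{ for all closed points }t\in B\}.$$

**Proposition 2.1.** Consider the conditions:

- **(V)** $\operatorname{Hom}^\bullet_{\mathfrak N^0}(\widetilde F,\widetilde G(-d))=0$ for all $F,G\in\mathcal A$ and $d\ge1$.
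- **(G)** The objects $\widetilde A(i)$, $i\in\mathbb Z$, generate $D^b(\mathfrak N^0)$.

If (V) holds, then $\pi_*:\mathcal D\to D^b(X')$ is fully faithful. If (G) also holds, it is an equivalence.

*Proof.* **Step 1: deformation to the normal cone.** Put $\mathcal I^i=\mathcal O$ for $i\le0$, and consider the smooth stack
$$\varpi:\mathfrak R=\Big[\operatorname{Spec}_{X'}\bigoplus_{i\in\mathbb Z}\mathcal I^i\Big/\mathbb G_m\Big]\longrightarrow X'.$$
Let $u$ be the element $1$ in degree $-1$. Its zero locus is $\iota:\mathfrak N\hookrightarrow\mathfrak R$, with complement $X'$. The complement of the common zero locus of the elements of positive degree is $X$, and $X\cap\mathfrak N=E$. For $K\in D^b(\mathfrak R)$ there are triangles
$$K(j+1)\xrightarrow{u}K(j)\to\iota_*\iota^*K(j).$$
They have two consequences.

(i) We have $K|_{X'}=\operatorname{hocolim}_d\varpi_*K(-d)$. Hence $\varpi_*K\to K|_{X'}$ is an isomorphism if $\iota^*K$ has twists $\le0$. It is an isomorphism on $R\Gamma$ if $R\Gamma(\mathfrak N,\iota^*K(-d))=0$ for all $d\ge1$.

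(ii) If $\iota^*K$ has twists $\ge1-r$, then $\varpi_*K\to\pi_*(K|_X)$ is an isomorphism. Indeed, the same map for $K(j)$ is an isomorphism for $j\gg0$ by Serre's theorem, and (2.1) lets us descend to $j=0$.

Let $\mathcal G\subset D^b(\mathfrak R)$ consist of the $K$ such that $\iota^*K$ has twists in $[1-r,0]$. Applying (ii) to $K^\vee\otimes K'$ shows that restriction $\mathcal G\to D^b(X)$ is fully faithful. Its image is thick and contains $\pi^*D^b(X')\otimes\mathcal O(jE)$ for $0\le j<r$. These generate $D^b(X)$ by Orlov's blow-up formula, so $\mathcal G\simeq D^b(X)$.

Under this equivalence $\iota^*K=\widetilde{K|_E}$. By (i) and (ii), $\pi_*$ corresponds to restriction to $X'$.

**Step 2: full faithfulness.** Let $\mathcal C\subset D^b(\mathfrak N)$ consist of the $\widetilde F$ such that $F|_{E_t}\in\mathcal A$ for all $t$. For $K,K'\in\mathcal C$ and $d\ge1$, the perfect complex $f_*(K^\vee\otimes K'(-d))$ has zero derived fibres by (V). Thus
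$$\operatorname{Hom}^\bullet(\mathcal C,\mathcal C(-d))=0\qquad(d\ge1).\tag{2.2}$$
The category $\mathcal D$ corresponds to $\{K:\iota^*K\in\mathcal C\}$. By (i) and (2.2), restriction to $X'$ is fully faithful on it.

**Step 3: essential surjectivity.** Assume (G). We first show that the objects $\widetilde{A_B}(i)\otimes f^*C$, with $C\in D^b(B)$, generate $D^b(\mathfrak N)$. If $K\in D_{qc}(\mathfrak N)$ is right orthogonal to them, then $f_*(\widetilde{A_B}(i)^\vee\otimes K)=0$ for all $i$. Pass to an affine étale cover of $B$ on which $\mathfrak N$ is a product. There (G) gives $K=0$. Generation follows from Neeman's theorem on compact generators [Ne].

With (2.2), this gives a semiorthogonal decomposition $D^b(\mathfrak N)=\langle\mathcal C(i)\rangle_{i\in\mathbb Z}$, in which each object has finitely many components.

Given an object of $D^b(X')$, let $K$ be its pullback to $\mathfrak R$, and choose $a\le b$ with $\iota^*K\in\langle\mathcal C(a),\dots,\mathcal C(b)\rangle$. If $a<b$, take the decomposition triangle $K_{>a}\to\iota^*K\to K_a$, and let $K'$ be the fibre of $K\to\iota_*K_a$. Then $K'|_{X'}=K|_{X'}$.

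The triangle $K_a(1)[1]\to\iota^*\iota_*K_a\to K_a$ and the octahedral axiom show that $\iota^*K'$ is an extension of $K_{>a}$ by $K_a(1)$. So it lies in $\langle\mathcal C(a+1),\dots,\mathcal C(b)\rangle$. After finitely many such steps we may assume $\iota^*K\in\mathcal C(b)$. Since $\mathcal O(1)$ is trivial on $X'$, the object $K(-b)|_X\in\mathcal D$ is a preimage of the given object. ∎

## 3. Exceptional collections from quadratic forms

For a vector $a$ and a set of indices $I$, write $a_I=\sum_{i\in I}a_i$ and $\deg a=\sum_ia_i$. Let $\epsilon_I$ be the indicator vector of $I$, and let $\mathbf 1=(1,\dots,1)$. *Dominant* means non-increasing.

We use Bott's theorem in the following form. Let $\mathcal U$ be the tautological bundle on $\mathrm{Gr}(s,V)$ and let $\kappa\in\mathbb Z^s$ be dominant. The *index* $n$ of $\kappa$ is the number of $i$ with $\kappa_i+s-i<0$. If $\Sigma^\kappa\mathcal U^\vee$ has nonzero cohomology, then
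$$\kappa_i\ge-n\quad(i\le s-n),\qquad \kappa_i\le-(N-s+n)\quad(i>s-n).\tag{3.1}$$
If $n=0$, the cohomology is $\Sigma^\kappa V^\vee$ in degree zero. We call a complex *acyclic* if all its cohomology groups vanish.

Let $U$ be the tautological bundle on $\mathrm{Gr}(k,V)$. Fix an irrational number $\vartheta$, and put $\rho_i=\frac{k+1}2-i$. For $0\le\gamma<1/k$ the form
$$q_\gamma(v)=\sum_iv_i^2-\gamma(\deg v)^2$$
is positive definite on $\mathbb R^k$.

For each $k$-element subset $J\subset\mathbb Z/N$, consider the dominant $\lambda\in\mathbb Z^k$ with $\{\lambda_i-i\bmod N\}=J$. Choose one of them minimizing $q_\gamma(\lambda+\rho-\vartheta\mathbf 1)$. Call the resulting set $\Lambda$ of $\binom Nk$ weights a *$\gamma$-system*.

For $|I|=n\ge1$ put
$$\psi_I(v)=v_I-\gamma n\deg v,\qquad w_n=Nn(1-\gamma n)-n(k-n).$$

**Lemma 3.1.** If $\lambda$ belongs to a $\gamma$-system, every weight $a$ of the $\mathrm{GL}_k$-module $\Sigma^\lambda$ satisfies
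$$|\psi_I(a-\vartheta\mathbf 1)|\le w_{|I|}/2\quad\text{for all nonempty }I.\tag{3.2}$$

*Proof.* Let $v=\lambda+\rho-\vartheta\mathbf 1$. After sorting its coordinates, $v\pm N\epsilon_I$ competes in the same minimization. The inequalities $q_\gamma(v\pm N\epsilon_I)\ge q_\gamma(v)$ say that $|\psi_I(v)|\le\frac12Nn(1-\gamma n)$.

Let $I_1$ and $I_2$ be the first and the last $n$ indices. Then $\psi_{I_2}(\lambda)\le\psi_I(a)\le\psi_{I_1}(\lambda)$ and $\psi_{I_1}(\rho)=-\psi_{I_2}(\rho)=\frac12n(k-n)$. This gives (3.2). ∎

**Theorem 3.2.** For $0<\gamma<1/k$ and any $\gamma$-system $\Lambda$, the bundles $\Sigma^\lambda U^\vee$, $\lambda\in\Lambda$, ordered by $\deg\lambda$, form a full strong exceptional collection on $\mathrm{Gr}(k,V)$.

*Proof.* **Step 1: exceptionality.** Let $\lambda,\lambda'\in\Lambda$, and let $\Sigma^\kappa\subset\Sigma^{\lambda'}\otimes(\Sigma^\lambda)^\vee$ be a summand whose bundle is not acyclic. Suppose that its index $n$ is positive, and let $I$ be the last $n$ indices. By (3.1),
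$$\psi_I(\kappa)=(1-\gamma n)\kappa_I-\gamma n\kappa_{I^c}\le-(1-\gamma n)n(N-k+n)+\gamma n^2(k-n)=-w_n.$$
By (3.2), $\psi_I\ge-w_n$ on all weights of the tensor product. So equality holds, $\kappa$ minimizes $\psi_I$ among these weights, and
$$\kappa=\big((-n)^{k-n},(k-n-N)^n\big),$$
where exponents denote repetition. This is a character of $\mathrm{GL}_{k-n}\times\mathrm{GL}_n$.

The $\psi_I$-minimal part of the tensor product is $P'\otimes P^\vee$. Here $P'$ and $P$ are the irreducible modules for this subgroup with highest weights $\lambda'$ and $(\lambda_{n+1},\dots,\lambda_k,\lambda_1,\dots,\lambda_n)$. It contains the character $\kappa$, so $P'\cong P\otimes\kappa$ by Schur's lemma. Thus
$$\lambda'_i=\lambda_{i+n}-n\quad(i\le k-n),\qquad\lambda'_{k-n+i}=\lambda_i+k-n-N\quad(i\le n).$$
Hence $\lambda$ and $\lambda'$ have the same residue set $J$, and so they are equal. This contradicts $\deg\lambda'=\deg\lambda-nN$.

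Therefore $n=0$, all $\kappa_i\ge0$, and there is no higher cohomology. If $\deg\lambda'\le\deg\lambda$, then $\kappa=0$. This summand occurs only for $\lambda=\lambda'$, and then exactly once.

**Step 2: fullness is independent of the choice of minimizers.** It suffices to change one minimizer. Both collections are exceptional by Step 1. Suppose the old one is full, and let $\mathcal B$ be generated by the unchanged objects. Then $D^b(\mathrm{Gr}(k,V))/\mathcal B\simeq D^b(\mathbb C)$. The new object is nonzero in this quotient, since the classes of an exceptional collection are linearly independent. So the new collection is full.

**Step 3: varying $\gamma$.** Let $\gamma_0\in[0,1/k)$. For $\gamma$ near $\gamma_0$, positive definiteness confines the minimizers to a fixed finite set. So for $\gamma$ close enough to $\gamma_0$, every $\gamma$-system is a $\gamma_0$-system. By Step 2, fullness is a locally constant property of $\gamma\in(0,1/k)$.

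The unique $0$-system is given by $|\lambda_i+\rho_i-\vartheta|<N/2$ for all $i$. Equivalently, $|\lambda_i-\vartheta|<(N-k+1)/2$ for all $i$. This is a twist of Kapranov's collection, which is full [Kap]. So fullness holds for small $\gamma$, and hence for all $\gamma\in(0,1/k)$. ∎

## 4. The category $\mathcal A$ and the vanishing theorems

Let $U\subset S$ be the tautological bundles on $W$, and let $z=(S/U)^\vee$. Put
$$m=k+1,\qquad h=2k+1,\qquad\beta=N/h\ge1.$$
We give $\Sigma^\lambda U^\vee\otimes z^c$ the highest weight $(\lambda\,|\,c)\in\mathbb Z^m$. Then $L=\det U^\vee\otimes\det S^\vee$ has weight $\zeta=(2,\dots,2\,|\,1)$, of degree $h$.

### 4.1. Definition

Take $\gamma=2/h$ and an irrational $\vartheta$ with $|\vartheta-\frac{l-k}2|<\frac12$. Let $\Lambda$ be a $\gamma$-system. Then
$$w_n=\beta n(h-2n)-n(k-n)=(2\beta-1)n(m-n)-(\beta-1)n.$$
The inequalities (3.2) are strict, because their left sides are irrational.

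For $\lambda\in\Lambda$ let $c_\lambda$ be the unique integer such that
$$b_\lambda:=c_\lambda+\vartheta+\frac{\deg\lambda-k\vartheta}h\quad\text{satisfies}\quad-\frac m2<b_\lambda<1-\frac m2.\tag{4.1}$$
Define
$$\mathcal E_\lambda=\Sigma^\lambda U^\vee\otimes L^{c_\lambda},\qquad\mathcal A=\langle\mathcal E_\lambda:\lambda\in\Lambda\rangle\subset D^b(W).$$
Tensoring $\mathcal E_\lambda$ with a tensor power of $V$ or $V^\vee$ makes it $\mathrm{PGL}(V)$-equivariant. So Section 2 applies to $\mathcal A$.

A weight $(a\,|\,0)+c_\lambda\zeta$ of $\mathcal E_\lambda$ can be written as
$$y+b_\lambda\zeta-\vartheta\mathbf 1,\qquad y=(a-\vartheta\mathbf 1\,|\,0)-\frac{\deg\lambda-k\vartheta}h\,\zeta.\tag{4.2}$$
Here $\deg y=0$, and $y_I=\psi_I(a-\vartheta\mathbf 1)$ if $m\notin I$. For $I\subset\{1,\dots,m\}$ of size $n\in[1,k]$, Lemma 3.1 applied to $I$ or to its complement gives
$$|y_I|<\tfrac12w_n\ \ (m\notin I),\qquad|y_I|<\tfrac12w_{m-n}=\tfrac12w_n-g\ \ (m\in I),\tag{4.3}$$
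where $g=(\beta-1)(\frac m2-n)$.

In particular $|y_m|<w_k/2=\beta k/2\le l/2$, the last inequality being equivalent to $k\le l$. We also have $c_\lambda=y_m+b_\lambda-\vartheta$ and $|b_\lambda-\vartheta+l/2|<1$. Since $c_\lambda$ is an integer,
$$-l\le c_\lambda\le0.\tag{4.4}$$

### 4.2. Weight estimates

The *constituents* of a $\mathrm{GL}(V)$-equivariant complex on $M_+$ are the composition factors of its cohomology sheaves. All those occurring below have the form $\Sigma^\kappa S^\vee$, and we denote them by $\kappa$. A complex whose constituents are all acyclic is acyclic. In a triangle, each constituent of one term occurs in one of the other two.

Fix $n\in[1,k]$, and put $\nu(\kappa)=-(\kappa_{m-n+1}+\dots+\kappa_m)$. For a complex, let $\nu$ be the maximum over its constituents. This is subadditive under tensor products.

By the relative Bott theorem, $p_{+*}$ sends the irreducible bundle of highest weight $\xi$ either to zero or to a shift of $\Sigma^\kappa S^\vee$, where $(\kappa_i+m-i)_i$ is the decreasing rearrangement of $(\xi_i+m-i)_i$. The first $k$ entries of the latter are already decreasing. So there are two possibilities for the positions $I$ of its $n$ smallest entries:
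$$\nu(\kappa)=\begin{cases}-\xi_I-n,&I=\{m-n,\dots,m-1\},\\-\xi_I,&I=\{m-n+1,\dots,m\}.\end{cases}\tag{4.5}$$

For the rest of this section let $F=\mathcal E_\lambda$, $G=\mathcal E_{\lambda'}$, $b=b_\lambda$, $b'=b_{\lambda'}$ and $d\in\mathbb Z$. Put
$$\delta=d+b-b'\in(d-1,d+1),\qquad\eta=\beta n-\delta,\qquad\nu_*=2n\delta+w_n-n.$$
Note that
$$n-\delta-2g=\eta-(\beta-1)(m-n)\le\eta.\tag{4.6}$$

**Lemma 4.1.** Suppose that $\Sigma^\kappa S^\vee$ is not acyclic and $\deg\kappa=-h\delta$. If $\kappa$ has index $0$, then $\delta\le0$. If it has index $m$, then $\delta\ge m$. If it has index $n\in[1,k]$, then
$$\nu(\kappa)\ge\nu_*+\max(0,\eta).$$

*Proof.* The first two claims follow from (3.1) and $N\ge h$. In the third case, the two halves of (3.1) give $\nu(\kappa)\ge h\delta-n(m-n)$ and $\nu(\kappa)\ge nN-n(m-n)$. That is,
$$\nu(\kappa)\ge h\max(\delta,\beta n)-n(m-n).$$
On the other hand, $\nu_*=2n\delta+(h-2n)\beta n-n(m-n)$. So $\nu(\kappa)-\nu_*$ is at least $2n\eta$ if $\eta\ge0$, and at least $(h-2n)|\eta|$ if $\eta<0$. ∎

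**Lemma 4.2.** For all $d\in\mathbb Z$, each non-acyclic constituent of $p_{+*}(F^\vee\otimes G\otimes L^{-d})$ has index $0$ or $m$.

*Proof.* The weights of $F^\vee\otimes G\otimes L^{-d}$ have the form $y'-y-\delta\zeta$, of degree $-h\delta$. Let $n\in[1,k]$. By (4.3), the two cases of (4.5) give $\nu(\kappa)<\nu_*$ and $\nu(\kappa)<\nu_*+n-\delta-2g$ respectively. By (4.6) and Lemma 4.1, index $n$ is impossible. ∎

### 4.3. The negative side

**Proposition 4.3.** Conditions (V) and (G) hold for $\pi_-$.

*Proof.* Here $r=l+1$, so (4.4) gives $\widetilde{\mathcal E}_\lambda=\bar p^*\Sigma^\lambda U^\vee(c_\lambda)$. Thus (G) follows from Theorem 3.2.

Let $d\ge1$ and $j=c_{\lambda'}-c_\lambda-d$. By (2.1), $\operatorname{Hom}^\bullet(\widetilde F,\widetilde G(-d))$ vanishes if $j<0$, and equals $H^\bullet(W,F^\vee\otimes G\otimes L^{-d})$ if $j\ge0$.

In the second case, compute this cohomology by pushing forward along $p_+$. A non-acyclic constituent cannot have index $0$, since $\delta>0$. It cannot have index $m$, since every weight $\xi$ of the bundle has $\xi_m=j\ge0$. By Lemma 4.2 there is no such constituent. ∎

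### 4.4. The positive side

**Proposition 4.4.** Condition (V) holds for $\pi_+$.

*Proof.* Write $p=p_+$. Here $r=m$, so $\widetilde F$ and $\widetilde G$ have twists in $[-k,0]$. We must show that
$$\mathcal H=\bar p_*\big(\widetilde F^\vee\otimes\widetilde G(-d)\big)\in D^b(M_+)$$
is acyclic for $d\ge1$. If $d>k$, then $\mathcal H=0$ by (2.1). So assume $1\le d\le k$, which gives $0<\delta<m$.

**Two descriptions of $\mathcal H$.** Beilinson's resolution of the relative diagonal expresses $G$ equivariantly as an iterated extension of the objects
$$p^*C_e\otimes L^{-e},\qquad C_e=p_*(G\otimes\Omega_p^e\otimes L^e)[e],\qquad0\le e\le k.$$
Hence $\widetilde G$ is an iterated extension of the $\bar p^*C_e(-e)$. Put
$$\mathcal T_e=p_*(F^\vee\otimes L^{-e-d})\otimes C_e.$$
By (2.1), $\bar p_*(\widetilde F^\vee(-j))$ maps isomorphically to $p_*(F^\vee\otimes L^{-j})$ for $j\le k$, and it is zero for $j>k$. Therefore:

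1. $\mathcal H$ is an iterated extension of the $\mathcal T_e$ with $e\le k-d$.
2. The cone of the restriction map $\mathcal H\to p_*(F^\vee\otimes G\otimes L^{-d})$ is an iterated extension of the $\mathcal T_e$ with $e\ge m-d$.

Suppose that $\mathcal H$ has a non-acyclic constituent $\kappa$. Its degree is $-h\delta$. By Lemma 4.1, its index $n$ lies in $[1,k]$, and
$$\nu(\kappa)\ge\nu_*+\max(0,\eta).\tag{4.7}$$
We contradict this using (1) if $2n\ge m$ and (2) if $2n<m$.

**A bound for $\nu(\mathcal T_e)$.** Put
$$P=n-g-b-e-d,\qquad Q_0=\min(e-n,0),\qquad Q_1=b'-g+\min(e,n-1).$$
The weights of $F^\vee\otimes L^{-e-d}$ are $-y-(b+e+d)\zeta+\vartheta\mathbf 1$. So (4.3) and (4.5) give
$$\nu\big(p_*(F^\vee\otimes L^{-e-d})\big)<\tfrac12w_n+2n(b+e+d)-n\vartheta-n+\max(0,P).$$

Since $\Omega_p=U\otimes z$, the weights of $\Omega^e_p$ are $\xi=e\,\epsilon_{\{m\}}-\epsilon_K$, with $K\subset\{1,\dots,k\}$ of size $e$. For these, $-\xi_I\le\min(e,n)$ if $m\notin I$, and $-\xi_I\le\min(e,n-1)-e$ if $m\in I$. Hence
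$$\nu(C_e)<\tfrac12w_n-2n(b'+e)+n\vartheta+\max(Q_0,Q_1).$$
Adding the two bounds,
$$\nu(\mathcal T_e)<\nu_*+\max(0,P)+\max(Q_0,Q_1).\tag{4.8}$$

**The case $2n\ge m$.** Here $g\le0$. By (1), $\kappa$ occurs in some $\mathcal T_e$ with $e\le k-d$. We have $Q_0\le0$, and (4.1) gives
$$\begin{aligned}
Q_1&\le b'-g+k-d=b+k-\delta-g<\tfrac m2-\delta-g,\\
P+Q_0&\le-g-b-d=-b'-\delta-g<\tfrac m2-\delta-g,\\
P+Q_1&\le n-\delta-2g.
\end{aligned}$$
All three right sides are at most $n-\delta-2g$, hence at most $\eta$ by (4.6). So (4.8) contradicts (4.7).

**The case $2n<m$.** Here $g\ge0$. By (2) and Lemma 4.2, $\kappa$ occurs in some $\mathcal T_e$ with $e\ge m-d$. We have $Q_0\le0$, and (4.1) gives
$$P\le n-b-m<n-\tfrac m2<0,\qquad Q_1\le b'+n-1<n-\tfrac m2<0.$$
So (4.8) gives $\nu(\kappa)<\nu_*$, again contradicting (4.7). ∎

## 5. Proof of Theorem A

Propositions 2.1, 4.3 and 4.4 prove everything except the last assertion. For that it remains to check (G) for $\pi_+$ when $k=l$. This condition involves only the diagram (1.1), so we may use convenient models.

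First take the projective flop
$$\overline X=\mathbb P_W(\mathcal O\oplus L^{-1}),\qquad\overline X_\pm=\mathbb P_{M_\pm}(\mathcal O\oplus\mathcal N_\pm),\qquad\mathcal N_\pm=(p_{\pm*}L)^\vee.$$
The line bundle $\pi_-^*\omega_{\overline X_-}\cong\pi_+^*\omega_{\overline X_+}$ is trivial on $W$, because there it is pulled back from both $M_-$ and $M_+$. Tensoring with it therefore preserves $\mathcal D$. By the projection formula, the image of $\Phi$ is invariant under the Serre functor of $\overline X_+$.

This image is admissible, being equivalent to the derived category of a smooth projective variety. By Serre duality its left and right orthogonals coincide. The derived category of a connected variety has no nontrivial completely orthogonal decomposition, so $\Phi$ is an equivalence for this model.

Next take the open local model
$$X=\operatorname{Tot}(L^{-1})\xrightarrow{q}W,\qquad X_\pm=\operatorname{Tot}\mathcal N_\pm.$$
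Every object of $D^b(X_+)$ extends to $\overline X_+$. So $\pi_{+*}:\mathcal D\to D^b(X_+)$ is an equivalence here too.

Let $\varepsilon:X_\pm\to\mathfrak N_\pm^0$ be the quotient maps. In this model $\mathfrak R=[(\operatorname{Tot}\mathcal N\times\mathbb A^1)/\mathbb G_m]$ retracts onto $\mathfrak N^0$. The retraction restricts to $q$ on $X$ and to $\varepsilon$ on $X_\pm$. Pulling back $\widetilde F$ along it and using Step 1 of Proposition 2.1 gives
$$\pi_{\pm*}q^*F\cong\varepsilon^*\widetilde F.\tag{5.1}$$

On the negative side, (5.1) and Theorem 3.2 show that the $q^*\mathcal E_\lambda$ generate $\mathcal D$. Hence on the positive side the $\varepsilon^*\widetilde{\mathcal E}_\lambda$ generate $D^b(X_+)$. For $K\in D_{qc}(\mathfrak N_+^0)$ we have
$$\operatorname{Hom}^\bullet(\varepsilon^*\widetilde{\mathcal E}_\lambda,\varepsilon^*K)=\bigoplus_{i\in\mathbb Z}\operatorname{Hom}^\bullet(\widetilde{\mathcal E}_\lambda(i),K).$$
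So the $\widetilde{\mathcal E}_\lambda(i)$ have zero right orthogonal, and (G) follows from [Ne]. ∎

## 6. Proof of Theorem B

We pass through matrix factorizations, as Ueda did for the $G_2$ flop [U]. We use two known results.

- **Knörrer periodicity** [I, Sh, H2]. For a regular section of a vector bundle $\mathcal F$ on a smooth variety, the derived category of its zero locus is equivalent to the $\mathbb G_m$-equivariant derived factorization category of the induced function on $\operatorname{Tot}\mathcal F^\vee$.
- **Hirano's theorem** [H1, Theorem 1.1]. Let $X_\pm$ be smooth $\mathbb G_m$-varieties with functions of the same weight. Let $\mathcal P\in D^b(X_-\times_{\mathbb A^1}X_+)$ be equivariant, with support proper over both factors. If the integral functor $D^b(X_-)\to D^b(X_+)$ with kernel $\mathcal P$ is fully faithful, or an equivalence, then so is the induced functor of equivariant derived factorization categories.

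Apply Theorem A to $X=\operatorname{Tot}_E(L^{-1})$ and $X_\pm=\operatorname{Tot}_{Z_\pm}((p_{\pm*}L)^\vee)$, with $\mathbb G_m$ scaling the fibres. The section $\sigma$ defines flat functions $X_\pm\to\mathbb A^1$ of weight one, with the same pullback to $X$. It suffices to represent $\Phi$ by a kernel as in Hirano's theorem.

Let $\mathcal D^{gr}$ be the category of equivariant complexes on $X$ whose underlying complex lies in $\mathcal D$. Taking invariants shows that $\pi_{\pm*}$ are fully faithful on it. By (5.1) in families, the image of $\pi_{-*}$ contains the generators of $D^b([X_-/\mathbb G_m])=D^b(\mathfrak N_-)$ found in Step 3 of Proposition 2.1. So $\pi_{-*}$ is an equivalence.

Both pushforwards are linear over $\operatorname{Perf}[\mathbb A^1/\mathbb G_m]$ as functors of stable $\infty$-categories. Thus $\Phi$ has an equivariant lift with the same linearity. By [BFN, Theorem 1.2], colimit-preserving functors between quasi-coherent categories of perfect stacks, linear over a base, have kernels on the fibre product. So $\Phi$ has an equivariant quasi-coherent kernel $\mathcal P$ on $X_-\times_{\mathbb A^1}X_+$.

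The pushforward of $\mathcal P$ to $X_-\times X_+$ is $(\mathrm{id}\boxtimes\Phi)(\mathcal O_\Delta)$. This is perfect, since $\mathcal O_\Delta$ lies in the subcategory generated by box products of perfect complexes. Hence $\mathcal P$ is bounded and coherent.

Finally, $X_\pm$ are proper over $X_0=\operatorname{Spec}_B\bigoplus_{i\ge0}f_*L^i$. Each $E_t$ maps to a point of $X_0$, so $\Phi$ commutes with tensoring by perfect complexes pulled back from $X_0$. Consequently $\Phi(\mathcal O_x)$ is supported over the image of $x$ in $X_0$. So $\mathcal P$ is supported on $X_-\times_{X_0}X_+$, which is proper over both factors. ∎

## 7. Proof of Theorem C

A noncommutative crepant resolution of $R$ is the endomorphism ring of a reflexive module that is maximal Cohen–Macaulay over $R$ and has finite global dimension.

Let $k=l$, so that $\beta=1$ and $g=0$. The inequalities (4.3) then define a convex, $\mathfrak S_m$-invariant subset $\Pi$ of $\{\deg y=0\}$.

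Every bundle $\Sigma^\lambda U^\vee\otimes L^c$ with weights in $\Pi+b\zeta-\vartheta\mathbf 1$, for some $b\in(-\frac m2,1-\frac m2)$, is one of the generators of $\mathcal A$. Indeed, $\lambda$ satisfies (3.2) strictly. So $\Lambda\cup\{\lambda\}$ is exceptional by Step 1 of Theorem 3.2, and fullness forces $\lambda\in\Lambda$.

**New generators.** Write $b_\lambda=t+s$ with $t\in\mathbb Z$ and $0<s<1$. Let $(\mu\,|\,c-t)$ be the highest weight of $\mathcal E_\lambda$, and let $j=\#\{i:\mu_i>c\}$. Put
$$\kappa=(\mu_1-1,\dots,\mu_j-1,c,\mu_{j+1},\dots,\mu_k),\qquad T_\lambda=\Sigma^\kappa S^\vee\otimes\textstyle\bigwedge^jU^\vee\otimes z^{-t}.$$
For each weight $\xi$ of $T_\lambda$, the vector $\xi+b_\lambda\epsilon_{\{m\}}$ lies in the convex hull of the permutations of $\kappa+(1^j,s,0^{k-j})$. These are the permutations of $(\mu\,|\,c+s)$. The only vertices that occur have last coordinate $c+s$, and they occur with multiplicity one.

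Since $\zeta=2\cdot\mathbf 1-\epsilon_{\{m\}}$, the composition factors of $T_\lambda$ are therefore $\mathcal E_\lambda$, once, and bundles $\mathcal E_{\lambda'}$ with $b_{\lambda'}=b_\lambda$ whose highest weight has smaller Euclidean norm $\|y\|$. By induction, $T=\bigoplus_\lambda T_\lambda$ generates $\mathcal A$.

**Cohomology.** Consider $T_\lambda^\vee\otimes T_{\lambda'}\otimes L^{-d}$, with $\delta$ as in §4.2.

- If $0<\delta<m$, it is acyclic by Lemmas 4.1 and 4.2.
- If $\delta\le0$, it is a pullback from $M_+$ tensored with $\bigwedge^jU\otimes\bigwedge^{j'}U^\vee\otimes z^{t-t'+d}$, where $t-t'+d\le0$. By Bott's theorem it has no higher direct images under $p_+$. All non-acyclic constituents of its direct image have index $0$, so it has only $H^0$.
- If $\delta\ge m$, it has only top cohomology, by Serre duality and $\omega_W=L^{-m}$.

Thus, in the local model of §5, $q^*T$ has no higher self-extensions, and
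$$\Gamma:=\operatorname{End}(q^*T)=\bigoplus_{i\in\mathbb Z}H^0(W,\mathcal End(T)\otimes L^i).$$
This is the endomorphism ring of the reflexive $R$-module $\bigoplus_iH^0(T\otimes L^i)$. It is maximal Cohen–Macaulay because no twist of $\mathcal End(T)$ by a power of $L$ has intermediate cohomology.

Since $q^*T$ generates $\mathcal D$, Theorem A gives equivalences of dg categories $\operatorname{Perf}\Gamma\simeq\mathcal D\simeq D^b(X_\pm)$. So $\Gamma$ is homologically smooth, and hence has finite global dimension. ∎
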